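\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\A}{\mathbb A}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\Qpb}{\overline{\mathbb Q}_p}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sA}{\mathscr A}
\newcommand{\sK}{\mathscr K}
\newcommand{\Oh}{\widehat{\mathscr O}}
\newcommand{\m}{\mathfrak m}
\newcommand{\bI}{\mathbf I}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
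\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\AJ}{AJ}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\cl}{cl}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{assumptions}[thm]{Assumptions}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\title[Non-vanishing of Norm-Compatible Families]{Non-vanishing of Norm-Compatible Families of Special Cycles on Unitary Shimura Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The special cycles of Gan, Gross and Prasad on Shimura varieties for $\mathrm U(n,1)\times \mathrm U(n-1,1)$ give rise to norm-compatible families over anticyclotomic towers. The analogue of Mazur's conjecture on Heegner points predicts that these families are not torsion. For compact Shimura varieties and every $n\ge 2$ we prove this, under a Heegner hypothesis, for a dense set of members of every non-Eisenstein $p$-adic family that is ordinary at the prime defining the tower and unrestricted at a second prime above $p$. The first prime may be inert or split. The proof combines an explicit reciprocity law with a non-vanishing theorem for periods in sets of automorphic representations of positive density.
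\end{abstract}

\maketitle

\section{Introduction}

Let $\mathcal E/\Q$ be an elliptic curve with good ordinary reduction at $p$, and let $\mathcal K$ be an imaginary quadratic field satisfying the Heegner hypothesis. Heegner points of $p$-power conductor can be assembled into points $y_r\in \mathcal E(\mathcal K_r)\otimes\Z_p$ over the layers of the anticyclotomic $\Z_p$-extension, with
\begin{equation}\label{compatible}
\Tr_{\mathcal K_{r+1}/\mathcal K_r}y_{r+1}=y_r .
\end{equation}
The zero sequence also satisfies \eqref{compatible}. The applications to Iwasawa theory therefore rest on Mazur's conjecture, proved by Cornut and Vatsal \cite{Cor,Vat}, that $(y_r)$ is not torsion.

Boumasmoud, Brooks and Jetchev \cite{BBJ} built sequences satisfying \eqref{compatible}, at an inert prime, out of special curves on a unitary Shimura threefold. Such families now exist for the Gan--Gross--Prasad cycles \cite{GGP} on $\mathrm U(n,1)\times\mathrm U(n-1,1)$ for all $n$; see \cite{Loe,Liu,LS}. At split primes, Liu \cite{Liu} conjectured that the family is non-zero whenever the Galois representation is absolutely irreducible. Liu, Tian and Xiao \cite{LTX} showed, for admissible $p$, that its non-vanishing forces the Iwasawa Selmer module to have rank one and gives one divisibility in the main conjecture. They record that the non-vanishing itself is known only for $n=1$.

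This article proves the non-vanishing for a dense set of members of a $p$-adic family, for every $n\ge2$ and at both inert and split primes. Both residual representations, the hermitian spaces and the tame level are prescribed in advance.

\subsection{Main theorem}

Let $F\ne\Q$ be a totally real field and $E\subset\CC$ a CM quadratic extension of $F$. Let $n\ge2$, and let $W\subset V$ be hermitian spaces over $E$ that have signatures $(n-1,1)$ and $(n,1)$ at the distinguished real place and are positive definite at the others. Put $G_V=\mathrm U(V)$, $G_W=\mathrm U(W)$ and $G=G_V\times G_W$, and let $H\cong G_W$ be the diagonal subgroup. The varieties $\Sh_K(G)$ are projective of dimension $2n-1$ over $E$. The Hecke translates of the Shimura varieties of $H$ are the \emph{special cycles}; they have codimension $n$. The case $n=2$ is that of \cite{BBJ}.

Fix a place $v\mid p$ of $F$ and a factorizable level $K^v=K_V^v\times K_W^v$ away from $v$. Fix a finite set $S\ni v$ outside which every finite place is allowable (Section \ref{ss:level}); it need not contain the other places above $p$. Let $\cO$ be the ring of integers of a large finite extension of $\Q_p$, with residue field $\F$. Let $\m_V$ and $\m_W$ be maximal ideals, with residue field $\F$, of the spherical Hecke algebras of $G_V$ and $G_W$ over $\cO$ away from $S$, and let $\m$ be the resulting ideal for $G$. Write $X$ and $Y$ for the Shimura varieties of $G_V$ and $G_W$ with the pro-$p$ levels at $v$ fixed in Section \ref{ss:level}.

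\begin{assumptions}\label{ass}\leavevmode
\begin{enumerate}[A.]
\item $H^i(X_{\bar E},\F)_{\m_V}=0$ for $i\ne n$, and $H^i(Y_{\bar E},\F)_{\m_W}=0$ for $i\ne n-1$.
\item The $\Gal(\bar E/E)$-module $H^{2n-1}((X\times Y)_{\bar E},\F(n))_\m$ is non-zero and has no trivial Jordan--H\"older factor.
\item The automorphic representations of $G_V$ and $G_W$ that contribute to the localized cohomology, with any level at $v$ and algebraic coefficients at $v$, have cuspidal base change.
\item At each finite place $w\ne v$, Plancherel-almost every irreducible tempered representation of $G(F_w)$ with a $K_w$-fixed vector has a non-zero $H(F_w)$-invariant linear form.
\end{enumerate}
\end{assumptions}

Shrinking the level at $v$ produces completed local Hecke algebras $\T_V$ and $\T_W$ (Section \ref{ss:hecke}). A \emph{classical point} is an irreducible representation $\pi=\pi_V\boxtimes\pi_W$ of $G(\A_f)$ that contributes to $H^{2n-1}(\Sh_{K^vK_v}(G)_{\bar E},\Qpb)_\m$ for some $K_v$. It defines a point of $\Spec\T_V\times\Spec\T_W$ and a Galois representation
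\[
\rho_\pi=\Hom_{G(\A_f)}\bigl(\pi,\ \varinjlim_K H^{2n-1}(\Sh_K(G)_{\bar E},\Qpb(n))\bigr).
\]
For a place $\tau\mid p$ outside $S$, put $d=[F_\tau:\Q_p]$. Let $E_\infty/E$ be the $\Z_p^d$-extension inside the ring class field $E[\tau^\infty]$, and put $\Lambda=\cO[[\Gal(E_\infty/E)]]$. If $\pi$ is ordinary at $\tau$, each choice of test vector away from $\tau$ gives a norm-compatible family $(y_r)$ of classes of special cycles over $E_\infty$ (Section \ref{ss:family}).

\begin{thm}\label{thm:main}
Suppose that Assumptions \ref{ass} hold, and let $t_V\in\T_V$ and $t_W\in\T_W$ be non-zero. Then there is a classical point $\pi$ with $t_V(\pi_V)\,t_W(\pi_W)\ne0$ that has the following properties.
\begin{enumerate}[(i)]
\item Some special cycle has non-zero Abel--Jacobi class in $H^1(E,\rho_\pi)$.
\item Let $\tau\mid p$ be any place outside $S$, inert or split in $E$, at which $\m$ is ordinary. For a suitable test vector the family $(y_r)$ is not $\Lambda$-torsion. Moreover, there is a non-zero $f\in\Lambda$ such that the specialization of $(y_r)$ at a character $\chi$ is non-zero whenever $f(\chi)\ne0$.
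\end{enumerate}
\end{thm}

Thus the classical points satisfying Mazur's conjecture are dense in $\Spec\T_V\times\Spec\T_W$ for the product of the Zariski topologies. When $d=1$, the specializations in (ii) are non-zero for all but finitely many $\chi$.

\begin{cor}\label{cor:chow}
Suppose in addition that $\m$ is ordinary at such a place $\tau$. For every sufficiently small $K_v$,
\[
\operatorname{rank}\CH^n\bigl(\Sh_{K^vK_v}(G)_{E'}\bigr)\ge p^{id}-O(p^{i(d-1)}),
\]
where $E'\subset E_\infty$ is the subfield with Galois group $(\Z/p^i)^d$ over $E$.
\end{cor}

\begin{rem}
Assumptions A--C say that $\m$ is non-Eisenstein. Assumption A is the vanishing known for generic ideals; see \cite{CS} and \cite[Appendix D]{LTXZZ}. By the Eichler--Shimura relation, B reduces to finding a split place whose Frobenius does not have the eigenvalue $1$ on the residual Rankin--Selberg representation. Assumption C holds if the two residual Galois representations are absolutely irreducible. Assumption D is the Heegner hypothesis. It is automatic at split places and at hyperspecial ones, and at any place it holds for a suitable maximal $K_w$ (Lemma \ref{lem:heegner}). There is no restriction on $p$.
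\end{rem}

\begin{rem}
The conjecture for an individual $\pi$ given in advance remains open, and we do not prove Zariski density in $\Spec(\T_V\widehat\otimes\T_W)$. Part (ii) needs a place $v\ne\tau$ above $p$; such a place exists for a set of $\tau$ of density one. Part (i) verifies, on a dense set, the non-vanishing hypothesis in the rank one theorem of \cite{LS}. The results of \cite{LTX} do not apply directly, since our $\pi$ may be ramified at $v$.
\end{rem}

\subsection{Strategy of proof}

Theorem \ref{thm:main} rests on two statements about holomorphic forms of weight $n+1$ on both groups. These pairs lie in the same $p$-adic family as the classical points, but outside the range of weights that carry cycles.
\begin{itemize}
\item Any two sets of holomorphic representations of $G_V$ and $G_W$ that have positive density, in the sense of Section \ref{ss:large}, contain a pair with non-zero period (Theorem \ref{thm:periods}).
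\item A combination of special cycles whose \'etale class vanishes modulo $p^N$ at a deep enough level has periods divisible by $p^{N-c}$ (Proposition \ref{prop:rec}).
\end{itemize}
The first statement must allow arbitrary sets, because a $p$-adic condition such as ordinarity has no archimedean description. In this it differs from the averages over spectral families in \cite{NV,MRY}. We prove it by showing that the kernel of a spectral projector cannot concentrate along special subvarieties. The use of Hecke operators for such a purpose goes back to Rudnick and Sarnak \cite{RS}; see also \cite{BLL}. Our use of ultraproducts is modelled on Popa's asymptotic orthogonality \cite{Pop}.

The second statement is an explicit reciprocity law. Detecting a class through its specializations outside the geometric range is a familiar method \cite{Kat,CH}. Our proof uses the Hodge--Tate period map, in the spirit of \cite{Pan,RC}.

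Section \ref{sec:sv} sets up the notation. The first statement is proved in Section \ref{sec:periods}. The second, and part (i) of the theorem, are proved in Section \ref{sec:main}. Section \ref{sec:norm} deduces part (ii) and the corollary.

\section{Unitary Shimura Varieties}\label{sec:sv}

Write $\A$ for the ad\`eles of $F$, and $D$ for the orthogonal complement of $W$ in $V$. Fix an isomorphism $\CC\cong\Qpb$ under which the distinguished embedding of $F$ induces $v$. The space $V$ is anisotropic, so all its subspaces are non-degenerate. The quotients $[G_*]=G_*(F)\backslash G_*(\A)$, for $*\in\{V,W\}$, are compact, and we give them volume one.

\subsection{Compact-open subgroups}\label{ss:level}

A finite place $w$ is \emph{allowable} if it is unramified in $E$, the group $K_{V,w}$ is the stabilizer of a self-dual lattice that is a sum of lattices in $W_w$ and $D_w$, and $K_{W,w}=K_{V,w}\cap G_W(F_w)$.

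Choose a lattice $M\subset V_v$ that is a sum of lattices in $W_v$ and $D_v$, and put
\[
K_{*,m}=\{g\in G_*(F_v):(g-1)M\subset p^{m+2}M\}=\exp(p^m\mathfrak L_*),\qquad m\ge0 .
\]
Here $\mathfrak L_*$ is a lattice in the Lie algebra $\mathfrak g_*$ of $G_*(F_v)$. These are uniform pro-$p$ groups. Let $X_m$ and $Y_m$ be the Shimura varieties of levels $K_V^vK_{V,m}$ and $K_W^vK_{W,m}$, and put $X=X_0$ and $Y=Y_0$. All our levels are torsion-free at $v$, so the varieties are smooth and the transition maps are \'etale.

\subsection{Completed Hecke algebras}\label{ss:hecke}

Put $\widetilde H_V=\varprojlim_N\varinjlim_m H^n(X_{m,\bar E},\cO/p^N)_{\m_V}$. The localized homology of the tower is computed by a perfect complex over the local ring $\cO[[K_{V,0}]]$. By Assumption A, this complex is a free module placed in degree $n$. Hence the localized cohomology vanishes outside degree $n$ at every level, and
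\begin{equation}\label{eq:control}
\widetilde H_V\cong C(K_{V,0},\cO)^h,\qquad H^n(X_{m,\bar E},\mathbb L)_{\m_V}=(\widetilde H_V\otimes\mathbb L)^{K_{V,m}}
\end{equation}
for every continuous representation $\mathbb L$ of $K_{V,0}$ of finite rank. Define $\T_V$ as the closure of the spherical Hecke algebra in $\End_{K_{V,0}}(\widetilde H_V)\cong M_h(\cO[[K_{V,0}]])$. Define $\T_W$ in the same way. The next estimate is standard and goes back to M.~Harris.

\begin{lem}\label{lem:harris}
Let $K_0$ be a uniform pro-$p$ group of dimension $e$, let $K_m=K_0^{p^m}$, and let $\mathbb L$ be a finite-dimensional $p$-adic representation of $K_0$. If $x\in\cO[[K_0]]$ is non-zero, its kernel on $(C(K_0,\cO)\otimes\mathbb L)^{K_m}$ has dimension $O(p^{m(e-1)})$.
\end{lem}

\begin{proof}
We may assume that the reduction $\bar x$ is non-zero. For large $m$, the group $K_m$ acts trivially on the reduction of a stable lattice in $\mathbb L$. It therefore suffices to bound the cokernel of $\bar x$ on $\F[K_0/K_m]$. The graded ring of $\F[[K_0]]$ is $\F[T_1,\dots,T_e]$. The cokernel is no larger than the quotient of this ring by the $T_i^{p^m}$ and by the leading monomial of the symbol of $\bar x$.
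\end{proof}

\subsection{Special cycles and Abel--Jacobi maps}\label{ss:cycles}

Let $K\subset G(\A_f)$ be compact open and $g\in G(\A_f)$. Translation by $g$ maps the Shimura variety of $H$ of level $H(\A_f)\cap gKg^{-1}$ to $\Sh_K(G)$. Let $\cZ_K(g)$ be the push-forward of its fundamental cycle. This defines a Hecke-equivariant map from $\cO[H(\A_f)\backslash G(\A_f)/K]$ to $\CH^n(\Sh_K(G))\otimes\cO$.

A classical point $\pi$ occurs in cohomology only in degree $2n-1$. A Hecke operator projecting onto the $\pi$-isotypic part thus makes every cycle of codimension $n$ null-homologous. For $E'/E$ finite and $\phi\in(\pi^\vee)^K$ we obtain maps
\[
\AJ_\phi\colon\CH^n(\Sh_K(G)_{E'})\to H^1(E',\rho_\pi),
\]
compatible with push-forward in $K$ and in $E'$. For fixed $K$ and $\phi$ they lift compatibly to $H^1(E',T)$, for a lattice $T\subset\rho_\pi$ independent of $E'$; here we enlarge $\cO$ if necessary. The classes are unramified outside a fixed finite set of places.

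\subsection{Holomorphic forms}\label{ss:large}

One of $V\otimes_E\CC$ and its dual defines a variation of Hodge structure with $h^{1,-1}=1$ and $h^{0,0}=n$. Call this representation $V'$, and write $V'=W'\oplus D'$ for its decomposition under $G_W$. Let $\omega=\mathrm{Fil}^1$. The line bundle $\omega$ on $X$ restricts to the line bundle $\omega$ defined by $W'$ on $Y$.

Put $k=n+1$. A \emph{holomorphic form} means a section of $\omega^k$, viewed as a function on $[G_*]$. It is a lowest weight vector of a fixed discrete series representation of $G_*(F\otimes\mathbb R)$.

Let $\cA$ be a set of isomorphism classes of automorphic representations of $G_*$. For $K\subset K_*^v$ open, let $\cA_m(K)$ be the $\cA$-isotypic part of the space of holomorphic forms of level $KK_{*,m}$. We call $\cA$ \emph{large} if, for some $r$, there are $K_{*,0}$-equivariant maps
\[
\CC[K_{*,0}/K_{*,m}]\to\cA_m(K_*^v)^{\oplus r}
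\]
whose kernels have dimension $o([K_{*,0}:K_{*,m}])$. This is positive density, uniformly in the type at $v$.

\begin{lem}\label{lem:large}
Let $t\in\T_*$ be non-zero. The set of $\sigma$ whose Hecke eigenvalues define a continuous point of $\T_*$ with $t\neq0$ is large. So is the set of $\sigma$ such that $\sigma^\vee$ has this property.
\end{lem}

\begin{proof}
We take $*=V$; the other case is the same. Let $\mathbb L$ be the algebraic representation for which our discrete series is cohomological. It factors through the distinguished embedding, so it is a representation of $K_{V,0}$. Apply Lemma \ref{lem:harris} to a non-zero matrix entry of $t$. By \eqref{eq:control}, the regular representation of $K_{V,0}/K_{V,m}$ maps to $tH^n(X_{m,\bar E},\mathbb L)_{\m_V}$ with kernel of dimension $o([K_{V,0}:K_{V,m}])$.

This space is the sum of the $\sigma_f$-isotypic parts on which $t\ne0$. By Assumption C and the multiplicity formula (\cite{KMSW}, or \cite{Rog} for $n=2$), the archimedean components occurring with such a $\sigma_f$ are exactly the $n+1$ members of the discrete series packet, each once. So the space is isomorphic to $\cA_m(K_V^v)^{\oplus(n+1)}$. For the second assertion use $\mathbb L^\vee$ and dualize.
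\end{proof}

\subsection{Local periods}\label{ss:local}

Let $w$ be a finite place and $\Pi$ an irreducible tempered representation of $G(F_w)$. The Harish-Chandra function $\Xi$ of $G(F_w)$ is integrable over $H(F_w)$ \cite{Har}. Hence
\[
\mathcal I(\phi,\phi')=\int_{H(F_w)}\langle h\phi,\phi'\rangle\,dh
\]
converges absolutely on $\Pi$. This form is positive semi-definite. It is non-zero if and only if $\Hom_{H(F_w)}(\Pi,\CC)\ne0$; see \cite[Theorem 5]{Beu} and \cite[Chapter 6]{SV}. The latter space has dimension at most one \cite{AGRS}.

\begin{lem}\label{lem:heegner}
Assumption D holds at $w$ if $w$ splits in $E$, if $K_w$ is hyperspecial, or if $K_w$ is a suitable special maximal compact subgroup.
\end{lem}

\begin{proof}
At a split place every generic representation has an invariant form \cite{JPSS}. Otherwise take $K_w$ special and in Macdonald's standard case, as hyperspecial subgroups are. The spherical Plancherel measure is then absolutely continuous on the torus of unitary unramified characters \cite[Chapter V]{Mac}. The integral of the spherical function over $H(F_w)$ is analytic on this torus. It equals $\int\Xi>0$ at the origin, so it is non-zero almost everywhere.
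\end{proof}

\section{Hecke operators and periods}\label{sec:periods}

This section uses only Assumption D.

\begin{thm}\label{thm:periods}
Let $\cA$ and $\cB$ be large sets for $G_V$ and $G_W$. There are $\sigma\in\cA$, $\sigma'\in\cB$ and holomorphic forms $f\in\sigma$, $f'\in\sigma'$ such that $\int_{[G_W]}f\,\overline{f'}\ne0$.
\end{thm}

\subsection{Kernels}

Write $K_m=K_{V,m}$, $\cG=G_V(\A^v)$ and $\Gamma=G_V(F)\cap K_0$, where $\A^v$ includes the real places. Define $K_m'$, $\cG'$ and $\Gamma'$ in the same way for $W$. The lattice $\Gamma\subset\cG$ is cocompact, and $[G_V]=\Gamma\backslash(\cG\times K_0)$ by weak approximation.

Fix factorizable open subgroups $K\subset K_V^v$ and $K'\subset K_W^v$. Letting $f$ and $f'$ run over orthonormal bases of $\cA_m(K)$ and $\cB_m(K')$, put
\[
\mathcal P_m=\frac1{[K_0:K_m]}\sum_{f,f'}\Bigl|\int_{[G_W]}f\,\overline{f'}\Bigr|^2 .
\]
We must show that $\mathcal P_m>0$ for some $K$, $K'$ and $m$. For $x,y\in\cG$ define
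\[
A_m(x,y)=\frac1{[K_0:K_m]}\sum_{\kappa\in K_0/K_m}\sum_f f(x,\kappa)\overline{f(y,1)}\ \kappa\ \in\CC[K_0/K_m].
\]
Define $B_m(x,y)\in\CC[K_0'/K_m']\subset\CC[K_0/K_m]$ for $x,y\in\cG'$ in the same way. Give the group algebra the inner product for which the group elements are orthonormal. Since $\cA_m(K)$ is stable under $K_0$, and $\cB_m(K')$ under $K_0'$, we have
\begin{gather}
A_m(\gamma_1x,\gamma_2y)=\gamma_1A_m(x,y)\gamma_2^{-1}\qquad(\gamma_1,\gamma_2\in\Gamma),\label{eq:equiv}\\
\mathcal P_m=\iint_{(\Gamma'\backslash\cG')^2}\langle A_m(x,y),B_m(x,y)\rangle\,dx\,dy.\label{eq:Pm}
\end{gather}

Let $\mathrm{ev}_x\colon\cA_m(K)\to L^2(K_0/K_m)$ be the map $f\mapsto f(x,\cdot)$. Multiplication by $A_m(x,y)$ is the operator $\mathrm{ev}_x\mathrm{ev}_y^*$. There is a single $\varphi\in C_c^\infty(\cG)$ that acts as the identity on all the spaces $\cA_m(K)$. By Cauchy--Schwarz, the maps $\mathrm{ev}_x$ are therefore bounded and equicontinuous in $x$, uniformly in $m$. The same holds for $A_m$ and $B_m$ in operator norm.

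Fix a non-principal ultrafilter; all limits in $m$ are taken along it. Let $\sA$ be the tracial ultraproduct of the algebras $\CC[K_0/K_m]$. It consists of the sequences bounded in operator norm, modulo those whose $\ell^2$-norm tends to $0$. It is a finite von Neumann algebra, with Hilbert space completion $L^2(\sA)$. The kernels define bounded continuous functions $A$ and $B$ with values in $\sA$, and \eqref{eq:equiv} and \eqref{eq:Pm} pass to the limit.

The elements of $\Gamma$ are orthonormal in $\sA$, so they generate a copy of the group von Neumann algebra. In particular, the left and right actions of $\Gamma$ on $L^2(\sA)$ are each contained in a multiple of the regular representation.

\subsection{A stratification}

We sort the elements of $K_0/K_m$ by the largest rational subspace on which they are nearly rational. Let $U\subset V$ be an $E$-subspace and $\psi\colon U\to V$ an $E$-linear map. For $j\ge0$ consider
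\[
\{\kappa\in K_0/K_m:(\kappa-\psi)(U_v\cap M)\subset p^{m-j}M\}.
\]
This set is empty or a coset of a subgroup. Restricting the coefficients of an element of the group algebra to such a set does not increase the operator norm. So restriction defines an orthogonal projection of $L^2(\sA)$. Let $P_\psi$ be the supremum of these projections over $j$.

The projections $P_\psi$ commute and are countable in number. If $\psi$ and $\psi'$ have a common extension $\psi''$ to $U+U'$, then $P_\psi P_{\psi'}=P_{\psi''}$. Otherwise $P_\psi P_{\psi'}=0$. Put
\[
P_\psi^\circ=P_\psi-\sup\{P_{\psi'}:\psi'\text{ properly extends }\psi\},\qquad \Pi_i=\sum_{\dim U=i}P_\psi^\circ .
\]
The $P_\psi^\circ$ are pairwise orthogonal, and $\Pi_0+\dots+\Pi_{n+1}=1$. The map $u\mapsto\gamma_1u\gamma_2^{-1}$ carries the image of $P_\psi^\circ$ onto that of $P^\circ_{\gamma_1\psi\gamma_2^{-1}}$. Hence each $\Pi_i$ commutes with $\Gamma\times\Gamma$. Since $K_0'$ is the identity on $D$, we have
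\begin{equation}\label{eq:B0}
\Pi_0B=0 .
\end{equation}

The top stratum is explicit. The discrete abelian group $\bI=\mathfrak g_V/\mathfrak L_V$ embeds in $\sA$ by $\iota\mapsto(\iota_m)_m$, where $\iota_m=\exp(p^m\iota)$ for large $m$. It is normalized by $\Gamma$. For $U=V$, the projection $P_\psi$ vanishes unless $\psi\in\Gamma$. It follows that the elements $\iota\gamma$, with $\iota\in\bI$ and $\gamma\in\Gamma$, form an orthonormal basis of $\Pi_{n+1}L^2(\sA)$. The values of $B$ are orthogonal to $\iota\gamma$ unless $\gamma\in\Gamma'$ and $\iota\in\bI'=\mathfrak g_W/\mathfrak L_W$.

\subsection{The intermediate strata}

Let $w$ run over the degree one primes of $E$ of large norm $q$. We denote the place of $F$ below by the same letter, so that $G_V(F_w)=\mathrm{GL}_{n+1}(E_w)$. Put $t_w=\operatorname{diag}(\varpi_w,1,\dots,1)$ and $d_w=\#(K_wt_wK_w/K_w)=1+q+\dots+q^n$. On $L^2(\cG/K)$ define
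\[
(T_w\varphi)(x)=d_w^{-1/2}\sum_{g\in K_wt_wK_w/K_w}\varphi(xg).
\]
The regular representation is tempered, so $\|T_w\|\le n+1$. For compactly supported $\varphi$ we have $\|T_w\varphi\|=\|\varphi\|$ for almost all $w$.

Let $\sK$ be the Hilbert space of functions $\cG/K\times\cG/K\to L^2(\sA)$ that satisfy \eqref{eq:equiv} and are square-integrable modulo $\Gamma\times\Gamma$. Let $T_w^{(1)}$ denote $T_w$ in the first variable, and let $T_w^{(2)}$ denote $T_w^*$ in the second. In either variable, $\sK$ embeds in a multiple of $L^2(\cG/K)$. Therefore
\begin{equation}\label{eq:T}
\|T_w^{(1)}\|,\ \|T_w^{(2)}\|\le n+1,\qquad \lim_{q\to\infty}\|T_w^{(1)}C\|=\|C\|\quad(C\in\sK).
\end{equation}
The projector onto $\cA_m(K)$ commutes with Hecke operators, so
\begin{equation}\label{eq:comm}
T_w^{(1)}A=T_w^{(2)}A .
\end{equation}

\begin{prop}\label{prop:strata}
For $1\le i\le n$, one has $\Pi_iA=0$.
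\end{prop}

\begin{proof}
By \eqref{eq:T} and \eqref{eq:comm}, $\|\Pi_iA\|^2$ is the limit of $\langle T_w^{(1)}\Pi_iA,T_w^{(2)}\Pi_iA\rangle$. It suffices to show that $\langle T_w^{(1)}C,T_w^{(2)}C'\rangle\to0$ for all $C,C'\in\Pi_i\sK$. By \eqref{eq:T} we may restrict to a set with dense span. So take
\[
C(x,y)=\sum_{\gamma_1,\gamma_2\in\Gamma}\varphi_1(\gamma_1^{-1}x)\,\varphi_2(\gamma_2^{-1}y)\ \gamma_1u\gamma_2^{-1},
\]
where $\varphi_1,\varphi_2\in C_c(\cG/K)$ and $u\in P_\psi^\circ L^2(\sA)$, with $\dim U=i$. Take $C'$ of the same form, with data $\varphi_1',\varphi_2',u',\psi',U'$. We may assume $u,u'\ne0$. By compactness, $\psi$ and $\psi'$ are then restrictions of elements of $K_0$. So $U_1=\psi(U)$ and $U_2=\psi'(U')$ have dimension $i$.

Unfolding gives $\langle T_w^{(1)}C,T_w^{(2)}C'\rangle=\langle c_w\,u\,c_w',u'\rangle$, where
\[
c_w=\sum_{\gamma\in\Gamma}\langle\gamma T_w\varphi_1,\varphi_1'\rangle\,\gamma,\qquad c_w'=\sum_{\gamma\in\Gamma}\langle\gamma\varphi_2,T_w^*\varphi_2'\rangle\,\gamma^{-1}.
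\]
For compactly supported $\varphi$, the map $\ell^2(\Gamma)\to L^2(\cG)$ sending $\gamma$ to the left translate $\gamma\varphi$ is bounded. Hence $c_w$ and $c_w'$ are bounded in operator norm, uniformly in $w$.

The inner product $\langle\gamma_1u\gamma_2^{-1},u'\rangle$ vanishes unless $\gamma_1\psi\gamma_2^{-1}=\psi'$, which forces $\gamma_1U_1=U_2$. We may therefore replace $c_w$ by its restriction $\tilde c_w$ to $\{\gamma:\gamma U_1=U_2\}$. This set is empty or a coset of a subgroup, so $\tilde c_w$ is again bounded in operator norm. We claim that $\|\tilde c_w\|_2^2=O(1/q)$.

For large $q$, the coefficients of $c_w$ are $O(d_w^{-1/2})$. They are supported on elements $\gamma$ that lie in a fixed compact set away from $w$ and in $K_wt_wK_w$ at $w$. Let $M_w$ be the standard lattice at $w$. Then $\gamma M_w$ has index $q$ in $M_w$. Since $\Gamma$ is discrete, each such sublattice arises from $O(1)$ elements $\gamma$.

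For large $q$, the lattice $M_w$ is compatible with both decompositions $U_1\oplus U_1^\perp$ and $U_2\oplus U_2^\perp$. If $\gamma U_1=U_2$, then also $\gamma U_1^\perp=U_2^\perp$, so $\gamma M_w$ is compatible with the second one. There are only $O(q^{i-1}+q^{n-i})=O(q^{n-1})$ such sublattices of index $q$. As $d_w\ge q^n$, the claim follows.

A bounded sequence in $\sA$ that tends to $0$ in $2$-norm tends to $0$ strongly. Thus $\tilde c_wu\to0$, and $\langle\tilde c_w\,u\,c_w',u'\rangle\to0$.
\end{proof}

\subsection{The top stratum}

Put $\alpha(x,y,\iota)=\langle A(x,y),\iota\rangle$ and $\beta(x,y,\iota)=\langle B(x,y),\iota\rangle$. By \eqref{eq:equiv}, $\langle A(x,y),\iota\gamma\rangle=\alpha(x,\gamma y,\iota)$. By continuity, Proposition \ref{prop:strata} holds at every point $(x,y)$. Together with \eqref{eq:B0}, it shows that only the top stratum contributes to the limit of \eqref{eq:Pm}. Unfolding the sum over $\Gamma'$ gives
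\begin{equation}\label{eq:unfold}
\lim\mathcal P_m=\int_{\Gamma'\backslash\cG'}\int_{\cG'}\sum_{\iota\in\bI'}\alpha(x,xh,\iota)\,\overline{\beta(x,xh,\iota)}\,dh\,dx .
\end{equation}
By Bessel's inequality, both factors are square-integrable here. Likewise $\alpha(x,xg,\iota)$ is square-integrable over $x\in\Gamma\backslash\cG$, $g\in\cG$ and $\iota\in\bI$.

\begin{lem}\label{lem:homog}
The number $\alpha(x,xg,\iota)$ does not depend on $x$.
\end{lem}

\begin{proof}
Fix $\iota$, and choose $j$ so that $K_j$ centralizes it. Put $\Gamma_j=\Gamma\cap K_j$ and $\Theta_g(x)=\alpha(x,xg,\iota)$. This is a function on $\Gamma_j\backslash\cG=[G_V]/K_j$.

The function $\alpha(\cdot,\cdot,\iota)$ lies in $L^2(\Gamma_j\backslash(\cG\times\cG))$ and satisfies \eqref{eq:comm}. On this space, too, the two Hecke operators have norm at most $n+1$. Let $\Sigma$ be a large finite set of places other than $v$. Let $\alpha_\Sigma$ be the restriction of $\alpha$ to the set where $x^{-1}y\in\cG_\Sigma K^\Sigma$.

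Take $w\notin\Sigma$. Then $(T_w^{(1)}-T_w^{(2)})\alpha_\Sigma$ is supported, modulo $K$, on the pairs $(x,xgg_w)$ with $g\in\cG_\Sigma$ and $g_w\in K_wt_wK_w/K_w$. Its value there is $d_w^{-1/2}(\Theta_g(xg_w)-\Theta_g(x))$. Writing $R$ for right translation, we find, for a suitable Haar measure,
\[
\int_{\cG_\Sigma}\|R(t_w)\Theta_g-\Theta_g\|^2dg=\|(T_w^{(1)}-T_w^{(2)})(\alpha_\Sigma-\alpha)\|^2\le4(n+1)^2\|\alpha_\Sigma-\alpha\|^2 .
\]
As $\Sigma$ grows, the left side increases and the right side tends to $0$. So for each fixed $\Sigma$, the left side tends to $0$ as $q\to\infty$. For $\varphi\in C_c(\cG_\Sigma)$, the function $\Theta=\int\varphi(g)\Theta_g\,dg$ is then fixed by $K^\Sigma$ and satisfies $\|R(t_w)\Theta-\Theta\|\to0$. We must show that $\Theta$ is constant.

By strong approximation, the orthogonal complement of the characters in $L^2([G_V])$ has no $\mathrm{SL}_{n+1}(E_w)$-fixed vector. Since $n+1\ge3$, a $K_w$-fixed unit vector in it has matrix coefficient at most $2q^{-1/2}$ at $t_w$ \cite[Theorem 1.1]{Oh}. Hence $\Theta$ lies in the closed span of the characters. A character occurring in $\Theta$ gives a unitary Hecke character of $E$ whose values at degree one primes tend to $1$. By Hecke's equidistribution theorem it is trivial.
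\end{proof}

Write $\alpha_0(g,\iota)$ for this common value. Averaging over $x$ gives
\begin{equation}\label{eq:alpha0}
\alpha_0(g,\iota)=\lim\frac1{[K_0:K_m]}\sum_f\langle R(\iota_m)f,R(g)f\rangle .
\end{equation}
We may now average $\beta$ over $x$ in \eqref{eq:unfold}, working with one finite $\Gamma'$-stable subgroup of $\bI'$ at a time. The average $\beta_0$ is given by the analogue of \eqref{eq:alpha0}. Both $\alpha_0$ and $\beta_0$ are square-integrable, and
\begin{equation}\label{eq:limit}
\lim\mathcal P_m=\int_{\cG'}\sum_{\iota\in\bI'}\alpha_0(h,\iota)\,\overline{\beta_0(h,\iota)}\,dh .
\end{equation}

\subsection{Positivity}

By \eqref{eq:alpha0}, $\alpha_0$ is the product of a function $\alpha_f$ on $G_V(\A_f^v)\times\bI$ with the conjugate of the matrix coefficient of the lowest weight vector at infinity. The same holds for $\beta_0$. The matrix coefficient for $G_V$ restricts to the one for $G_W$, which is square-integrable. So the real places contribute a positive constant to \eqref{eq:limit}.

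Let $d\sigma$ be the Plancherel measure on the tempered representations $\sigma$ of $G_V(\A_f^v)$ with $\sigma^K\ne0$. It is a product of finite measures, almost all of mass one. Put $\theta_\sigma(g)=\tr(\sigma(g)e_K)$, where $e_K$ is the projector onto $K$-fixed vectors. For a function $a(\sigma)$ put $\check a=\int a(\sigma)\theta_\sigma\,d\sigma$. We use the same notation for $G_W$ and $K'$.

The function $\alpha_f$ is square-integrable, bi-$K$-invariant and positive definite. It commutes with the Hecke algebra of level $K$. By the Plancherel theorem,
\[
\alpha_f(g,\iota)=\int_{\widehat\bI}\overline{\check a_\zeta(g)}\,\zeta(\iota)\,d\zeta
\]
for square-integrable functions $a_\zeta(\sigma)\ge0$. In the same way $\beta_0$ gives functions $b_\zeta(\sigma')\ge0$, which depend only on $\zeta|_{\bI'}$. Parseval's formula on $\bI$ turns \eqref{eq:limit} into
\begin{equation}\label{eq:Q}
\lim\mathcal P_m=c\int_{\widehat\bI}Q(a_\zeta,b_\zeta)\,d\zeta,\qquad Q(a,b)=\int_{G_W(\A_f^v)}\overline{\check a(h)}\,\check b(h)\,dh,
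\end{equation}
with $c>0$. If $a,b\ge0$, then $Q(a,b)\ge0$. Indeed, it is the inner product of two square-integrable positive definite functions on $G_W(\A_f^v)$.

\begin{proof}[Proof of Theorem \ref{thm:periods}]
Averaging \eqref{eq:alpha0} over $K_V^v$ shows that the restriction $a_\zeta^\circ$ of $a_\zeta$ to the representations with $K_V^v$-fixed vectors does not depend on $K$. Define $b_\zeta^\circ$ in the same way.

Take $K=K_V^v$ and $g=1$ in \eqref{eq:alpha0}, and restrict to a finite subgroup of $\bI$. Since $\cA$ is large, the function $\zeta\mapsto\check a_\zeta^\circ(1)$ has average at least $1/r$ on every coset of every open subgroup of $\widehat\bI$. So $a_\zeta^\circ\ne0$ for almost all $\zeta$, and likewise $b_\zeta^\circ\ne0$. There are only countably many pairs $(K,K')$. By \eqref{eq:Q}, it suffices to find, for each such $\zeta$, a pair for which $Q(a_\zeta,b_\zeta)>0$.

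Choose sets $\Omega$ and $\Omega'$ of positive measure on which $a_\zeta^\circ$ and $b_\zeta^\circ$ are bounded away from $0$. By positivity, it is enough to arrange $Q(1_\Omega,1_{\Omega'})>0$. By the martingale convergence theorem there are a finite set $\Sigma\supset S\setminus\{v\}$ and a set $\Omega_\Sigma$ of representations at $\Sigma$, of positive measure, over which every fibre $\Omega_\sigma$ of $\Omega$ has measure at least $3/4$. Enlarging $\Sigma$, choose $\Omega'_\Sigma$ in the same way.

Shrink $K$ and $K'$ only at $\Sigma$. The integrability of $\Xi$ allows us to apply Fubini's theorem:
\[
Q(1_\Omega,1_{\Omega'})=\iint J(\sigma,\sigma')\,Q^\Sigma(1_{\Omega_\sigma},1_{\Omega'_{\sigma'}})\,d\sigma\,d\sigma',\qquad
J(\sigma,\sigma')=\int_{G_W(F_\Sigma)}\overline{\theta_\sigma}\,\theta_{\sigma'} .
\]
Here $\sigma$ and $\sigma'$ run over representations at $\Sigma$, and $Q^\Sigma$ is the form $Q$ at the remaining places.

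At those places $\check 1$ is the characteristic function of the level subgroup, and $K_{W,w}=K_{V,w}\cap G_W(F_w)$. Hence $Q^\Sigma(a,1)=\int a$ and $Q^\Sigma(1,b)=\int b$. For $0\le a,b\le1$, the inequality $Q^\Sigma(1-a,1-b)\ge0$ now gives
\[
Q^\Sigma(a,b)\ge\textstyle\int a+\int b-1 .
\]
So the factor $Q^\Sigma$ is at least $1/2$ on $\Omega_\Sigma\times\Omega'_\Sigma$.

The factor $J(\sigma,\sigma')$ is the sum of the local periods $\mathcal I(\phi,\phi)$ over an orthonormal basis of the $K\times K'$-fixed vectors in $\sigma^\vee\boxtimes\sigma'$. It is non-negative. By Assumption D and Section \ref{ss:local}, for almost every pair it is positive once the level is small enough. Some level therefore makes it positive on a subset of $\Omega_\Sigma\times\Omega'_\Sigma$ of positive measure.
\end{proof}

\section{The main theorem}\label{sec:main}

\subsection{Definition of the cycles}\label{ss:tower}

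Let $J_m\subset G(F_v)$ be generated by $K_{V,m}\times K_{W,m}$ and the diagonal copy of $K_{W,0}$. Put $Z_m=\Sh_{K^vJ_m}(G)$, so that $Z_0=X\times Y$. The group $H(F_v)\cap J_m=K_{W,0}$ is independent of $m$. Each $g\in G(\A_f^v)$ thus gives one Shimura variety $Y_g$ for $H$, with compatible maps $j_g\colon Y_g\to Z_m$ for all $m$. Every element $\xi$ of the Hecke module
\[
\mathcal C=\cO[H(\A_f^v)\backslash G(\A_f^v)/K^v]
\]
defines in this way a cycle $\xi_m$ on each $Z_m$.

Consider the line bundle $\mathcal F=\omega^k\boxtimes(\omega^{-k}\otimes\Omega_Y^{n-1})$. We have $j_g^*\mathcal F=\Omega_{Y_g}^{n-1}$. For $\Phi\in H^{n-1}(Z_{m_0},\mathcal F)$, let $\per_\Phi(g)$ be the Serre trace of $j_g^*\Phi$, and extend $\per_\Phi$ linearly to $\mathcal C$. Over $\CC$, the class $\Phi$ is a sum of terms $f\boxtimes\overline{f'}$ with $f,f'$ holomorphic. Up to a volume factor, $\per_\Phi(g)$ is $\int_{[H]}\Phi(hg)\,dh$.

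Let $L\subset\Qpb$ be a finite extension of $\Q_p$ that contains $E$ and $\cO$ and over which $\Phi$ is defined.

\begin{prop}\label{prop:rec}
There is a constant $c$, depending on $\Phi$, with the following property. For every $N$ there is an $m$ such that, for all $\xi\in\mathcal C$,
\[
\cl(\xi_m)=0\ \text{ in }H^{2n}(Z_{m,L},\cO/p^N(n))\quad\Longrightarrow\quad\per_\Phi(\xi)\in p^{N-c}\cO_L .
\]
\end{prop}

\subsection{The Hodge--Tate filtration}

We view the varieties as adic spaces over $L$ and work on their pro-\'etale sites. Write $\Oh$ for the completed structure sheaf and $\nu$ for the projection to the \'etale site. Let $\varepsilon$ be the cyclotomic character. Let $\mathbb V$ and $\mathbb W$ be the $L$-local systems on $X$ and $Y$ attached to $V'$ and $W'$. They come from representations of $K_{V,0}$ and $K_{W,0}$. We use the following facts.

\begin{enumerate}[(a)]
\item There is an exact sequence
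\[
0\to\mathrm{gr}^0\otimes\Oh\to\mathbb V\otimes_L\Oh\xrightarrow{\lambda_V}\omega\otimes\Oh(-1)\to0,
\]
where $\mathrm{gr}^0$ is the other graded piece of the Hodge filtration. There is a similar sequence on $Y$, with quotient map $\lambda_W$. They are compatible with the Hecke action and with the embedding of Shimura data \cite{DLLZ}, \cite[\S4]{RC}.
\item Identify $T_Y$ with $\mathcal Hom(\omega,\mathrm{gr}^0)$ by the Kodaira--Spencer map. The class in $H^1(Y,T_Y\otimes\Oh(1))$ of the sequence on $Y$ maps to a fixed non-zero multiple of the identity in
\[
H^0(Y_{\CC_p},T_Y\otimes R^1\nu_*\Oh(1))=\End(T_{Y_{\CC_p}}).
\]
This is the computation of the geometric Sen operator in \cite[\S5]{RC}.
\item At infinite level at $p$, the tower over $X_{\CC_p}$ is perfectoid, and $\lambda_V$ defines a map from it to $\PP^n$. The preimage of a small rational neighbourhood of a point is affinoid perfectoid. It comes from affinoids at finite level, and the functions of finite level are dense \cite{Sch15}, \cite[\S\S4.4--4.5]{BP}.
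\item For a proper smooth variety over $\CC_p$, the map $H^i(\Z/p^N)\otimes\cO_{\CC_p}\to H^i(\Oh^+/p^N)$ is an almost isomorphism, and so is its analogue for $\Z_p$ and $\Oh^+$ \cite[Theorem 5.1]{Sch13}.
\end{enumerate}

Put $R_N=\cO_{\CC_p}/p^N$, a discrete $\Gal(\bar L/L)$-module. For a proper smooth variety over $L$, fact (d) and the Hochschild--Serre spectral sequence show that
\begin{equation}\label{eq:prim}
H^i(R_N(j))\to H^i(\Oh^+/p^N(j))
\end{equation}
has kernel and cokernel killed by a power of $p$ depending only on $i$.

Let $Z=\varprojlim Z_m$. Over $Z$ we have $\mathbb V=\mathbb W\oplus L$. Put $s=\lambda_V(0,1)$. Let $\|\lambda_V|_{\mathbb W}\|$ denote the maximum of $|\lambda_V|$ on a $K_{W,0}$-stable lattice in $W'$. For an integer $r$, the quasi-compact open sets
\[
Z'=\{\|\lambda_V|_{\mathbb W}\|\ge|p^rs|\},\qquad Z''=\{\|\lambda_V|_{\mathbb W}\|\le|p^rs|\}
\]
cover $Z$. By (a), on each $Y_g$ we have $s=0$ and $\lambda_V|_{\mathbb W}=\lambda_W$. In particular, every $j_g$ lands in $Z'$.

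\begin{lem}\label{lem:log}
For large $r$, the class $\log\varepsilon$ vanishes in $H^1(Z'',\Oh)$.
\end{lem}

\begin{proof}
The inequality defining $Z''$ cuts out a small polydisc in $\PP^n$. Let $\widetilde U$ be its preimage in (c). It is stable under the profinite group
\[
\mathcal K=K_{W,0}\times\prod_{w\mid p,\ w\ne v}K_{V,w}\times\Gal(\bar L/L),
\]
and $Z''$ maps to $\widetilde U/\mathcal K$. It suffices to show that $\log\varepsilon$ is zero in $H^1(\mathcal K,\Oh(\widetilde U))$.

After choosing a basis of $\Z_p(1)$, we may view $s$ as a generator of $\omega\otimes\Oh$ over $\widetilde U$ on which $\mathcal K$ acts through $\varepsilon$. By the density in (c), there is a section $s_0$ of $\omega$, fixed by an open subgroup of $\mathcal K$, with $|s/s_0-1|\le|p^2|$. On that subgroup, $\log\varepsilon$ is the coboundary of $\log(s/s_0)$. Restriction to an open subgroup is injective on cohomology with rational coefficients.
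\end{proof}

Fix such an $r$. Let $\tr\colon H^{2n-2}(Y_g,\Oh(n-1))\to L$ be induced by (d) and the \'etale trace.

\begin{lem}\label{lem:Psi}
There is a class $\Psi\in H^{2n-2}(Z',\Oh(n-1))$ with $\tr(j_g^*\Psi)=\per_\Phi(g)$ for all $g$.
\end{lem}

\begin{proof}
Let $\PP\cong\PP^{n-1}$ be the space of quotient lines of $W'$. On $Z'$, the bundle $\mathbb W\otimes_L\Oh$ has two quotient line bundles, given by $\lambda_V$ and $\lambda_W$. They define an exact tensor functor from $\mathrm{GL}(W')$-equivariant vector bundles on $\PP\times\PP$ to $\Oh$-modules on $Z'$. This functor sends $\mathscr O(-k)\boxtimes\Omega_\PP^{n-1}(k)$ to $\mathcal F^\vee\otimes\Oh(n-1)$.

By the K\"unneth formula,
\[
H^{n-1}\bigl(\PP\times\PP,\mathscr O(-k)\boxtimes\Omega_\PP^{n-1}(k)\bigr)=H^{n-1}(\PP,\mathscr O(-k))\otimes H^0(\PP,\Omega_\PP^{n-1}(k)).
\]
The two factors are non-zero and Serre dual. Their canonical invariant tensor therefore has non-zero restriction to the diagonal. Scale it so that this restriction is $\eta^{n-1}$, where $\eta\in H^1(\PP,\Omega^1_\PP)$ is the class of the tautological sequence.

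Since $\mathrm{GL}(W')$ is reductive, invariant cohomology classes are the same as Yoneda extensions of equivariant vector bundles. So the tensor pulls back to a class $\vartheta\in H^{n-1}(Z',\mathcal F^\vee\otimes\Oh(n-1))$. On $Y_g$ the two quotients agree. Hence $j_g^*\vartheta$ is the $(n-1)$-st power of the class in (b).

The Leray spectral sequence for $\nu$ identifies $H^{2n-2}(Y_{g,\CC_p},\Oh(n-1))$ with $H^{n-1}(Y_{g,\CC_p},\Omega^{n-1})$. By (b), it sends $j_g^*(\Phi\cup\vartheta)$ to a fixed non-zero multiple of $j_g^*\Phi$. Under this identification, the \'etale and Serre traces differ by a constant depending only on the dimension. To see this, map each component finitely onto $\PP^{n-1}$; pull-back multiplies both traces by the degree. A multiple of $\Phi\cup\vartheta$ is the required class.
\end{proof}

\subsection{The reciprocity law}

\begin{proof}[Proof of Proposition \ref{prop:rec}]
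By Lemma \ref{lem:log}, the class $\log\varepsilon\cup\Psi$ vanishes on $Z'\cap Z''$. By the Mayer--Vietoris sequence, there is a class $\Upsilon\in H^{2n-1}(Z,\Oh(n-1))$ with
\begin{equation}\label{eq:ext}
\Upsilon|_{Z'}=\log\varepsilon\cup\Psi .
\end{equation}
Both $Z$ and $Z'$ are quasi-compact and quasi-separated, so their cohomology commutes with inverting $p$. After multiplying $\Phi$ by a power of $p$, we may assume that $\Upsilon$, $\Psi$ and the identity \eqref{eq:ext} have coefficients in $\Oh^+(n-1)$.

Fix $N$. The reduction of $\Upsilon$ modulo $p^N$ comes from some $Z_m$, because $\Oh^+/p^N$ is an \'etale sheaf. In what follows, $c_1,c_2,c_3$ depend only on $n$. By \eqref{eq:prim}, the class $p^{c_1}\Upsilon$ comes from a class $\Upsilon_N\in H^{2n-1}(Z_{m,L},R_N(n-1))$. Cup product with $\Upsilon_N$, followed by the trace, gives an $\cO$-linear map
\[
H^{2n}(Z_{m,L},\cO/p^N(n))\to H^1(L,R_N).
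\]
By the projection formula, it sends the class of $Y_g$ to the trace of $j_g^*\Upsilon_N$.

Now apply \eqref{eq:prim} on $Y_g$. The class $p^{c_1}j_g^*\Psi$ comes from a class $\Psi_{g,N}$ with coefficients in $R_N(n-1)$. By \eqref{eq:ext}, the difference $j_g^*\Upsilon_N-\log\varepsilon\cup\Psi_{g,N}$ is killed by a bounded power of $p$. By (d) and Lemma \ref{lem:Psi}, the trace of $\Psi_{g,N}$ equals $p^{c_1}\per_\Phi(g)$, up to an element killed by a bounded power of $p$. So for all $\xi\in\mathcal C$,
\[
p^{c_2}\tr\bigl(\cl(\xi_m)\cup\Upsilon_N\bigr)=p^{c_3}\per_\Phi(\xi)\log\varepsilon\quad\text{in }H^1(L,R_N).
\]

If $\cl(\xi_m)=0$, then $p^{c_3}\per_\Phi(\xi)\log\varepsilon$ is divisible by $p^N$ in $H^1(L,\cO_{\CC_p})$. By Tate's theorem \cite{Tat}, $H^1(L,\CC_p)$ is a line with basis $\log\varepsilon$. The coboundaries have finite codimension in the Banach space of cocycles, so they are closed. Hence $H^1(L,\cO_{\CC_p})$ has bounded image in this line, and the proposition follows.
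\end{proof}

\subsection{Non-vanishing of the cycles}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
Put $t=t_V\otimes t_W$. Let $\cA$ be the set of $\sigma$ with $t_V(\sigma^\vee)\ne0$, and $\cB$ the set of $\sigma'$ with $t_W(\sigma')\ne0$, as in Lemma \ref{lem:large}. Both sets are large. Theorem \ref{thm:periods} gives a vector $f\boxtimes\overline{f'}\in\sigma\boxtimes\sigma'^\vee$ with non-zero period.

Average this vector over the diagonal copy of $K_{W,0}$, and write it as a sum of $G(\A_f^v)$-translates of $K^v$-fixed vectors. We obtain a class $\Phi$ as in Section \ref{ss:tower} and an element $\xi\in\mathcal C$ with $\per_\Phi(\xi)\ne0$. Let $x$ be the system of eigenvalues of $\sigma^\vee\boxtimes\sigma'$. It is a continuous point of $\T_V\widehat\otimes\T_W$ with $t(x)\ne0$. For every spherical Hecke operator $t'$ away from $S$, adjunction gives
\begin{equation}\label{eq:adj}
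\per_\Phi(t'\xi)=t'(x)\per_\Phi(\xi).
\end{equation}

Put $M_m=H^{2n-1}(Z_{m,\bar E},\cO(n))_\m$. The push-forward of $\F$ from $Z_m$ to $Z_0$ is a successive extension of constant sheaves. By Assumption A, the localized cohomology of $Z_m$ is therefore concentrated in degree $2n-1$, and $M_m$ is torsion-free. By Assumption B, $M_m\otimes\F$ has no trivial Jordan--H\"older factor. So $H^1(E,M_m)$ is torsion-free too. The cycle $\xi_m$ has a localized Abel--Jacobi class $z_m\in H^1(E,M_m)$.

Suppose that (i) fails at every classical point with $t(\pi)\ne0$. The space $M_m\otimes\Qpb$ is the sum of its $\pi$-isotypic parts, and $t$ acts on each by $t(\pi)$. Thus $tz_m$ is torsion, and so $tz_m=0$ for all $m$.

Fix $N$ and take $m$ as in Proposition \ref{prop:rec}. The group $H^{2n}(Z_{m,L},\cO/p^N(n))$ is finite. Its localization at $\m$ is $H^1(L,M_m/p^N)$, and the component of $\cl(\xi_m)$ there is the image of $z_m$. Choose a spherical Hecke operator $t'$ that kills the other localizations and is so close to $t$ that
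\[
t'=t\ \text{ on }M_m/p^N,\qquad t'(x)\equiv t(x)\bmod p^N .
\]
Then $\cl((t'\xi)_m)=0$. By Proposition \ref{prop:rec} and \eqref{eq:adj}, $t'(x)\per_\Phi(\xi)\in p^{N-c}\cO_L$. Letting $N\to\infty$ gives $t(x)\per_\Phi(\xi)=0$, a contradiction.
\end{proof}

\section{Norm-Compatible Families}\label{sec:norm}

Let $\tau\mid p$ be a place outside $S$, with uniformizer $\varpi$. The groups $H\subset G$ extend to reductive group schemes over $\cO_{F,\tau}$. For a smooth subgroup scheme $P$, write $P(\varpi)$ for the kernel of reduction.

\subsection{The distribution relation}\label{ss:family}

We recall the vertical relation of \cite{BBJ} in the one-step form due to Loeffler \cite{Loe}. The group $H$ has an open orbit on the flag variety of $G$, with trivial stabilizer. By Lang's theorem and smoothness, there is a Borel subgroup $\bar B\subset G$ over $\cO_{F,\tau}$ such that $H\times\bar B\to G$ is an open immersion.

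Choose a maximal torus of $\bar B$, and let $N$ be the opposite unipotent radical. Let $\delta$ be the value at $\varpi$ of a cocharacter of this torus that is positive on all roots in $N$. Put $N_r=\delta^rN(\cO_{F,\tau})\delta^{-r}$. Let $I\subset G(\cO_{F,\tau})$ be the Iwahori subgroup containing $N_0$, and put
\[
\cU=[I\delta I]=\sum_{u\in N_0/N_1}u\delta,\qquad H_r=H(F_\tau)\cap\delta^rI\delta^{-r}.
\]

\begin{lem}\label{lem:dist}
For $r\ge1$, the groups $H_r$ decrease to $\{1\}$. For any $I$-fixed vector $\phi$,
\[
\sum_{h\in H_r/H_{r+1}}h\,\delta^{r+1}\phi=\delta^r\,\cU\phi .
\]
Moreover, $H_r\bar B(F_\tau)=N_r\bar B(F_\tau)$.
\end{lem}

\begin{proof}
We have $G(\varpi)=H(\varpi)\bar B(\varpi)$. So each $u\in N_r$ is uniquely of the form $hb$, with $h\in H(\varpi)$ and $b\in\bar B(\varpi)$. The group $\bar B(\varpi)$ lies in $\delta^jI\delta^{-j}$ for all $j\ge0$. Hence $h\in H_r$ and $h\delta^{r+1}I=u\delta^{r+1}I$.

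Conversely, $H_r\subset N_r\bar B(F_\tau)$ and $H\cap\bar B=1$. So $u\mapsto h$ is a bijection $N_r\to H_r$, which gives the first and last assertions. It also shows that $H_r$ permutes the cosets $u\delta^{r+1}I$, for $u\in N_r/N_{r+1}$, transitively. The stabilizer of $\delta^{r+1}I$ is $H_{r+1}$, and the formula follows.
\end{proof}

A classical point $\pi$ is \emph{ordinary} at $\tau$ if $\cU$ has an eigenvector $\phi^{\mathrm{ord}}\in(\pi_\tau^\vee)^I$ whose eigenvalue $\alpha$ is a $p$-adic unit. We call $\m$ ordinary at $\tau$ if all its classical points are.

\begin{rem}
It suffices that one classical point be ordinary. Indeed, the trace of $\cU$ on the Iwahori-fixed vectors of an unramified principal series is given by an integral spherical Hecke operator \cite{Vig}, and ordinarity means that this trace is a unit. For $n=2$ and $\tau$ inert, the condition is $t_{1,0}+1,\ t_{0,1}+1\notin\m$ in the notation of \cite{BBJ}.
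\end{rem}

The determinant, Hilbert's Theorem 90 and the Artin map give a homomorphism $H(\A_f)\to\Gal(E_\infty/E)$. It is trivial on compact subgroups of $H(\A_f^\tau)$. Let $E'\subset E_\infty$ be finite over $E$. By Shimura reciprocity, $\Sh_{K_H}(H)$ is a scheme over $E'$ whenever $K_H$ has trivial image in $\Gal(E'/E)$. It then defines a cycle on $\Sh_K(G)_{E'}$ for $K\supset K_H$. For $\phi\in(\pi^\vee)^K$ put
\[
\ell_{E'}(\phi)=\vol(K_H)\AJ_\phi\bigl([\Sh_{K_H}(H)]\bigr)\in H^1(E',\rho_\pi).
\]
This does not depend on $K$ or $K_H$. The linear map $\ell_{E'}$ on $\pi^\vee$ is invariant under the kernel of $H(\A_f)\to\Gal(E'/E)$. These maps are compatible with corestriction. Part (i) of Theorem \ref{thm:main} says that $\ell_E\ne0$.

Let $E_r\subset E_\infty$ be the fixed field of the image of $H_r$. These fields exhaust $E_\infty$. For ordinary $\pi$ and a test vector $\phi^\tau$ away from $\tau$, put $\phi=\phi^{\mathrm{ord}}\otimes\phi^\tau$ and
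\[
y_r=\alpha^{-r}\vol(H_r)^{-1}\,\ell_{E_r}(\delta^r\phi),\qquad r\ge1 .
\]
Since $\ell_{E_r}$ is $H_r$-invariant, Lemma \ref{lem:dist} gives
\[
\Tr_{E_{r+1}/E_r}y_{r+1}=\alpha^{-r-1}\vol(H_r)^{-1}\sum_{h\in H_r/H_{r+1}}\ell_{E_r}(h\delta^{r+1}\phi)=y_r .
\]
Up to a constant, $\alpha^ry_r$ is the image under $\AJ_\phi$ of an integral cycle on one fixed variety of level $I$ at $\tau$. Hence all the $y_r$ come from $H^1(E_r,T)$ for one lattice $T\subset\rho_\pi$. By Assumption B, $T\otimes\F$ has no invariants over $E$, and hence none over the $p$-extensions $E_r$. So these groups are torsion-free, and $(y_r)$ is an element of the $\Lambda$-module $\varprojlim H^1(E_r,T)$.

\subsection{Non-vanishing of the family}

The next lemma is a qualitative form of the local Birch lemma, which is known at split places \cite{Liu}.

\begin{lem}\label{lem:birch}
Let $\pi$ be a classical point that is ordinary at $\tau$. Every non-zero $H(F_\tau)$-invariant linear form on $\pi_\tau^\vee$ is non-zero on $\delta\phi^{\mathrm{ord}}$.
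\end{lem}

\begin{proof}
By Assumption C and \cite{Car}, $\pi_\tau^\vee$ is tempered. It is thus a summand of the normalized induction $\mathrm{Ind}_{\bar B}^G\mu$, for any $\mu$ in a Weyl orbit of unitary unramified characters. The operators $[IaI]$, for dominant $a$ in the torus, have the eigencharacters $\mu\Delta^{1/2}$ on this induction. Here $\mu$ runs over the orbit and $\Delta$ is the modulus character of $\bar B$.

Choose $\mu$ so that $\mu\Delta^{1/2}$ occurs in $(\pi_\tau^\vee)^I$ and takes the value $\alpha$ at $\delta$. Its values at dominant $a$ are $p$-integral, since they occur in integral cohomology. They are units, because $\delta^ja^{-1}$ is dominant for large $j$. Hence $|\mu|_p=|\Delta^{-1/2}|_p$. This determines $\mu$ in its orbit and shows that it has trivial stabilizer in the Weyl group. By Bruhat's irreducibility theorem, $\pi_\tau^\vee=\mathrm{Ind}_{\bar B}^G\mu$. The $\alpha$-eigenspace of $\cU$ is a line.

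The $I$-fixed function supported on $\bar B(F_\tau)N_0$ is an eigenvector of $\cU$ with eigenvalue $\mu\Delta^{1/2}(\delta)$. So it is a multiple of $\phi^{\mathrm{ord}}$. By Lemma \ref{lem:dist}, $\phi_1=\delta\phi^{\mathrm{ord}}$ is supported on $\bar B(F_\tau)N_1=\bar B(F_\tau)H_1$, and it is $H_1$-invariant. After scaling, its restriction to $H(F_\tau)$ is the characteristic function of $H_1$.

The inner product on the induced representation is given by integration over the open orbit $H(F_\tau)$. Therefore $\mathcal I(\phi_1,\phi_1)=\vol(H_1)^2\ne0$. By multiplicity one, every invariant linear form is a multiple of $\mathcal I(\cdot,\phi_1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
Let $\pi$ be the point found in part (i). Choose $\phi^\tau$ such that $\ell_E$ is non-zero on $\pi_\tau^\vee\otimes\phi^\tau$. By Lemma \ref{lem:birch}, $\Tr_{E_1/E}y_1\ne0$.

The Iwasawa cohomology of $T$, with ramification in a fixed finite set, is computed by a perfect complex of $\Lambda$-modules whose formation commutes with specialization \cite{Nek}. Since $H^0(E,T\otimes\F)=0$, a minimal free model of this complex has the form $\Lambda^b\to\cdots$, with first term in degree $1$. So $H^1$ is a submodule of $\Lambda^b$, and the same holds after specializing at any character.

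The specialization of $(y_r)$ at the trivial character is $\Tr_{E_1/E}y_1$. Hence some coordinate $f\in\Lambda$ of $(y_r)$ is non-zero. It follows that $(y_r)$ is not torsion, and that its specialization at $\chi$ is non-zero whenever $f(\chi)\ne0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:chow}]
Take $\pi$ as in the theorem, and let $K=K^vK_v$ be such that $\pi^K\ne0$. Let $\chi$ be a character of $\Gal(E'/E)$ with $f(\chi)\ne0$. Then the projection of $\ell_{E'}$ to the corresponding eigenspace of $H^1(E',\rho_\pi)$ is non-zero.

The representation $\pi^\vee$ is spanned by translates of $K$-fixed vectors. So some special cycle on $\Sh_K(G)_{E'}$ has a non-zero component in that eigenspace. By Lemma \ref{lem:harris}, this applies to all but $O(p^{i(d-1)})$ of the $p^{id}$ characters of $\Gal(E'/E)$.
\end{proof}

\end{document}
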